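\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\frk}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{The scaling limit of the uniform random subdivision of the square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Start with the unit square and repeatedly cut a uniformly chosen square into four. Benjamini proposed this process as a toy model of two-dimensional quantum gravity. He conjectured that the number of squares needed to join two opposite corners has a non-degenerate scaling limit, and asked whether the shortest paths stabilize.

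We prove the conjecture and answer the question affirmatively. There is an exponent $\beta\in(0,1/3]$ such that the graph distance after $n$ cuts, divided by $n^\beta$, converges almost surely and uniformly to a random geodesic metric which induces the Euclidean topology. Shortest paths between two fixed points converge almost surely to a single curve. The proof treats the process as a tiling by dyadic squares of equal intrinsic size, in the sense of Gwynne, Holden, Pfeffer, and Remy, and uses the tiling at an earlier time to coarse grain the tiling at a later one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\BB S=[0,1]^2$. Consider the Markov chain on tilings of $\BB S$ by closed squares which starts from $\{\BB S\}$ and, at each step, picks a tile uniformly at random (regardless of its size) and cuts it into four congruent squares. For $z,w\in\BB S$, let $d^{(n)}(z,w)$ be the least number of tiles, after $n$ steps, whose union is connected and contains $z$ and $w$. Write $\mathbf 0=(0,0)$ and $\mathbf 1=(1,1)$.

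Benjamini~\cite{Ben10,Ben13} put this chain forward as an elementary way of producing a random length metric in the plane, and made the following conjecture.

\begin{conj}[Benjamini]\label{conj-ben}
There are deterministic numbers $\frk a_n$ such that $d^{(n)}(\mathbf 0,\mathbf 1)/\frk a_n$ has a non-degenerate limit.
\end{conj}

He also asked whether the geodesic stabilizes as the subdivision proceeds. The volume in this model is easy to describe: the normalized counting measure on tiles converges to a multiplicative cascade. Distances are much harder, since a path can cross between two subsquares at any point of their common side and can do so many times. Related questions have been resolved on hierarchical graphs~\cite{KKT16} and for Liouville quantum gravity (LQG)~\cite{DDDF20,GM21}. We know of no earlier proof of tightness for Benjamini's chain, or even of the existence of a distance exponent.

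In this paper we prove Conjecture~\ref{conj-ben}. Our starting point is an idea of Gwynne, Holden, Pfeffer, and Remy~\cite{GHPR20}. They discretize LQG by giving each dyadic square an intrinsic size and subdividing until that size drops below a threshold. The resulting tiles have very different Euclidean sizes, but each represents about the same amount of random geometry. In continuous time, Benjamini's chain is a tiling of this kind, and its tiles represent \emph{exactly} the same amount of geometry in law. We therefore use the tiles at an intermediate time, instead of the squares of a fixed grid, as the cells of our multi-scale arguments. Section~\ref{sec-discussion} describes the other ideas which we borrow.

\subsection{Definition of the model}\label{sec-def}

All squares are closed and parallel to the axes, and $|S|$ is the side length of $S$. A \emph{tiling} is a locally finite family of dyadic squares with disjoint interiors. A \emph{path} is a finite sequence of tiles in which consecutive tiles intersect, possibly only at a corner. Its \emph{length} is its number of terms and its \emph{diameter} is the $\ell^\infty$ diameter of its union. We write $d_\tau(A,B)$ for the least length of a path of the tiling $\tau$ whose first tile meets $A$ and whose last tile meets $B$. On points, $d_\tau$ satisfies the triangle inequality.

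Attach to the dyadic squares i.i.d.\ standard exponential \emph{lifetimes} $\omega=(E_S)$. Given a tiling $\tau$, declare its tiles to be born at time $0$. A square $S$ born at time $b$ is alive during $[b,b+E_S)$, after which its four children are born. Let $\tau_s$ be the tiling by the squares alive at time $s$. We set
\[
\mcl S_t:=\{\BB S\}_t,\qquad d_t:=d_{\mcl S_t},
\]
and let $b(S)$ be the birth time of $S$ in this process. The jump chain of $(\mcl S_t)$ is Benjamini's chain. Equivalently, $\mcl S_t$ consists of the maximal dyadic squares $S\subset\BB S$ whose size $M(S):=e^{-b(S)-E_S}$ is below $e^{-t}$. This is the subdivision rule of~\cite[Section 1.2]{GHPR20} with a different size function.

Besides the invariance of the dynamics under similarities which preserve the dyadic grid, we use three elementary properties throughout.
\begin{itemize}
\item \textit{Markov property.} Given the evolution up to time $u$, the tiles of $\mcl S_u$ evolve as independent rescaled copies of $(\mcl S_s)_{s\ge0}$. By the \emph{lifetimes inside} a tile of $\mcl S_u$ we mean its remaining lifetime and the lifetimes of its descendants.
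\item \textit{Monotonicity.} If $\tau'$ refines $\tau$, then $\tau'_s$ refines $\tau_s$. Every path of $\tau'$ projects to a path of $\tau$ which is no longer and whose union is no smaller.
\item \textit{Surgery.} If $\tau'$ refines $\tau$ and they agree outside a dyadic square $S$, then $d_{\tau'}-d_\tau$ is at most the graph diameter of the part of $\tau'$ in $S$. Indeed, one can replace the portion of a path between its first and last tiles in $S$.
\end{itemize}

\subsection{Main results}

\begin{thm}[Scaling limit]\label{thm-main}
There is a constant $\beta\in(0,1/3]$ and a random geodesic metric $\frk d$ on $\BB S$, inducing the Euclidean topology, such that a.s.
\[
\lim_{n\to\infty}\sup_{z,w\in\BB S}\left|n^{-\beta}d^{(n)}(z,w)-\frk d(z,w)\right|=0 .
\]
The random variable $\frk d(\mathbf 0,\mathbf 1)\in(0,\infty)$ is not a.s.\ constant.
\end{thm}

Thus Conjecture~\ref{conj-ben} holds, with almost sure convergence and with a pure power for $\frk a_n$. We next answer Benjamini's question.

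\begin{thm}[Geodesics stabilize]\label{thm-geo}
Fix distinct $z,w\in\BB S$. Almost surely, there is exactly one $\frk d$-geodesic from $z$ to $w$, and the unions of the tiles of any sequence of $d^{(n)}$-shortest paths from $z$ to $w$ converge to it in the Hausdorff distance.
\end{thm}

Both theorems are deduced in Section~\ref{sec-proofs} from a continuous-time statement, in which $\lambda=3\beta$.

\begin{thm}[Convergence in continuous time]\label{thm-cont}
There are constants $\lambda\in(0,1]$ and $\kappa>0$ and a random geodesic metric $D_\infty$ on $\BB S$, inducing the Euclidean topology, such that a.s.\ $\|e^{-\lambda t}d_t-D_\infty\|_\infty=O(t^{-\kappa})$ as $t\to\infty$.
\end{thm}

The proof has three parts. Section~\ref{sec-tight} shows that all macroscopic distances at time $t$ have the same order. Section~\ref{sec-coarse} shows that the metrics at two different times are bi-Lipschitz equivalent after rescaling. Section~\ref{sec-compare}, which is the main step, shows that they are nearly proportional.

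\subsection{Basic notation}

Distances in the plane are $\ell^\infty$ distances. The letters $C,c$ denote positive constants which may change from line to line, and $\|\cdot\|_p$ is the $L^p(\BB P)$ norm. We write $f\asymp g$ if $cg\le f\le Cg$. An event has \emph{overwhelming probability} if it fails with probability at most $C\exp(-T^a)$, where $T$ is a large parameter and $C,a>0$ are absolute constants.

Let $\mcl Z^k$ be the tiling of the plane by dyadic squares of side $2^{-k}$. Let $X^S_s$ be the graph diameter $\max_{z,w\in S}d_{\{S\}_s}(z,w)$ of the square $S$ at age $s$, with $X^S_s=1$ for $s<0$. We set
\[
X_t:=X^{\BB S}_t,\qquad x(t):=\BB E[X_t],\qquad \Omega_k(t):=\max_{S\subset\BB S,\ |S|=2^{-k}}X^S_{t-b(S)} .
\]
Any two points of $\BB S$ in the same square of $\mcl Z^k$ are at $d_t$-distance at most $\Omega_k(t)$.

\section{Relationship to earlier work}\label{sec-discussion}

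The proofs do not depend on this section.

\medskip\noindent\textbf{Hierarchical graphs.} Khristoforov, Kleptsyn, and Triestino~\cite{KKT16} constructed random metrics from multiplicative cascades on hierarchical graphs, a simplification also suggested by Benjamini. In that setting the pieces meet at single vertices, so the distance between the two marked vertices satisfies a scalar recursive distributional equation. There is no such equation for the square.

\medskip\noindent\textbf{Liouville quantum gravity.} The LQG metric was constructed in~\cite{DDDF20,GM21}, and in the supercritical phase uniqueness is due to~\cite{DG23}. Tightness of a graph distance built from balls of equal LQG mass was proved in~\cite{DD20}, and tightness of exponential metrics in higher dimensions in~\cite{DGZ23}. These works rely on Gaussian tools, on invariance under all translations, and on the continuity of the coarse-scale field. None of these is available here. In particular, adjacent squares of equal side can have very different birth times.

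\medskip\noindent\textbf{Borrowed ideas.} Besides the equal-size tiling, we take from~\cite[Section 5]{GHPR20} the method of bounding distances by a grid of rectangle crossings. Proving tightness by playing a variance bound against a ratio of quantiles is the strategy of~\cite{DD20,DDDF20}. Our variance bound is in the spirit of Aldous's inequality for increasing set-valued processes~\cite{Ald16}. Peierls arguments for squares of unrestricted sizes appear in work of Peled~\cite{Pel20}. Changing the environment to force a geodesic through a given pattern goes back to van den Berg and Kesten~\cite{vdBK93}, and the use of such ``shortcuts'' to compare two metrics is due to Gwynne and Miller~\cite{GM21}; see also~\cite{DG23}. Those two papers argue by contradiction with the optimal bi-Lipschitz constants. We instead cover almost all of a geodesic by shortcuts, which yields a rate of convergence.

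\section{Tightness}\label{sec-tight}

In this section we prove the following estimates.

\begin{prop}\label{prop-tight}
There are constants $\alpha,p_0>0$ for which the following hold for all $t\ge0$.
\begin{enumerate}
\item[(a)] For $s\in[0,t]$, we have $e^{-3(t-s)}x(t)\le x(s)\le Ce^{-\alpha(t-s)}x(t)$.
\item[(b)] For $p\ge p_0$ and $k\ge0$, we have $\|\Omega_k(t)\|_p\le1+Cp^22^{-k/p}x(t)$. In particular, $\BB P[X_t>rx(t)]\le Ce^{-c\sqrt r}$.
\item[(c)] For $\theta,\ep>0$ there is $\eta>0$, independent of $t$, such that with probability at least $1-\ep$ every path of $\mcl Z^0_t$ in $[-2,2]^2$ with diameter at least $\theta$ has length at least $\eta x(t)$.
\item[(d)] For $\theta,\ep,L>0$ there is $k$, independent of $t$, such that with probability at least $1-\ep$ every path of $\mcl Z^k_t$ in $[-2,2]^2$ with diameter at least $\theta$ has length greater than $Lx(t)$.
\end{enumerate}
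\end{prop}

We first prove lower bounds in terms of a small quantile $y(t)$ of an annulus crossing, and upper bounds in terms of $x(t)$. A variance bound then shows that $x(t)\asymp y(t)$.

\subsection{Lower and upper bounds}

For a unit square $S$, let $3S$ be the concentric square of side $3$. Let $Y^S_t$ be the least length of a path of $\mcl Z^0_t$ in $3S$ from $S$ to $\partial(3S)$. For a small absolute constant $\ep_1$, let $y(t)$ be the largest integer $n$ with $\BB P[Y^{\BB S}_t<n]\le\ep_1$. Then $y$ is non-decreasing, $\BB P[Y^{\BB S}_t\le y(t)]>\ep_1$, and $y(t)\le2x(t)$ by Markov's inequality.

\begin{lem}\label{lem-peierls}
If $\ep_1$ is small enough, then for each $\theta>0$ the following holds with probability tending to $1$ as $k\to\infty$, uniformly in $t$. Every path of $\mcl Z^k_t$ in $[-2,2]^2$ with diameter at least $\theta$ has length at least $\theta2^ky(t)/18$. Moreover, there is $\alpha>0$ such that $y(s)\le Ce^{-\alpha(t-s)}y(t)$ for $0\le s\le t$.
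\end{lem}

\begin{proof}
Rescale by $2^k$ and let $n=\lceil\theta2^k\rceil>4$. The unit squares visited by the path include a sequence of $n$ distinct squares in which consecutive ones intersect. There are at most $16\cdot4^k8^n$ such sequences. In each of them, at least $n/9$ squares $S$ are congruent modulo $3\BB Z^2$, so that the squares $3S$ have disjoint interiors and the variables $Y^S_t$ are independent. The probability that half of these have $Y^S_t<y(t)$ is at most $2^n\ep_1^{n/18}$. If this does not happen, the path has length at least $ny(t)/18$, since it crosses each annulus $3S\setminus S$. A union bound gives the first assertion.

Take $\theta=1$, and take $k$ so large that $2^k\ge36$ and the failure probability is at most $\ep_1/2$. Choose $s_0$ such that with probability at least $1-\ep_1/2$, all squares of side $2^{-k}$ in $3\BB S$ are born by time $s_0$ in the process started from $\mcl Z^0$. On this event $\mcl Z^0_{s+s_0}$ refines $\mcl Z^k_s$ in $3\BB S$. Hence $y(s+s_0)\ge2y(s)$, which gives the second assertion.
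\end{proof}

\begin{lem}\label{lem-moment}
Suppose that $x(s)\le Be^{-\alpha(t-s)}$ for all $s\in[0,t]$. Then $\|\Omega_k(t)\|_p\le1+Cp^22^{-k/p}B$ for all $k\ge 0$ and $p\ge p_0:=\max\{2,7/\alpha\}$.
\end{lem}

\begin{proof}
Let $J^S_s$ be the least number of tiles of $\{S\}_s$ which cover four curves, one crossing each of the left, right, top, and bottom halves of $S$ in the long direction. Each half of $\BB S$ consists of $2^{j-1}$ rows of $2^j$ squares of $\mcl Z^j$. In $\mcl Z^j_s$ these rows are independent, and each can be crossed by a path of expected length at most $2^jx(s)$. By Markov's inequality and monotonicity,
\[
\BB P\big[J^{\BB S}_s>4e2^jx(s)\big]\le4\exp(-2^{j-1}),\qquad j\ge1.
\]
Hence $\|J^S_s\|_p\le Cpx(s)$.

The four curves of $S$ form a connected set, and this set meets the corresponding set for each child of $S$. Following the descendants of $S$ down to a tile containing a given point shows that
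\[
\Omega_k(t)\le1+2\sum_{j\ge k}\ \max_{|S|=2^{-j},\ b(S)\le t}J^S_{t-b(S)} .
\]
For $|S|=2^{-j}$, the birth time $b(S)$ is a sum of $j$ standard exponentials and is independent of $(J^S_s)_{s\ge0}$. So the $p$th moment of the $j$th maximum is at most $4^j(CpB)^p(1+\alpha p)^{-j}\le2^{-j}(CpB)^p$. We conclude by summing the $L^p$ norms.
\end{proof}

\subsection{A variance bound}

\begin{lem}\label{lem-var}
Start the process from a finite set of unit squares with connected union. Let $Z(\tau)=d_\tau(A,B)$ for two fixed non-empty subsets $A,B$ of this union, and let $Z_t$ be the value of $Z$ at time $t$. Then $\BB E[Z_t]\le e^tZ_0$ and, for each $m>0$,
\[
\operatorname{Var}\log(m+Z_t)\le\int_0^t\min\{1,4x(s)/m\}\,ds .
\]
\end{lem}

\begin{proof}
Let $\nabla_Sf(\tau)$ be the change in $f$ when the tile $S\in\tau$ is cut. The generator is $\mcl Lf=\sum_{S\in\tau}\nabla_Sf$, and we write $P_s$ for the semigroup. The number of tiles has all moments, so the forward and backward equations apply to the functions below.

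Fix a shortest path. Cutting one of its tiles raises $Z$ by at most $1$, since any two children intersect. Cutting any other tile does not raise $Z$. Thus $0\le\mcl LZ\le Z$, which gives the first assertion and shows that $f:=\log(m+Z)$ satisfies $\mcl Lf\le1$. Hence $\sum_S\nabla_SP_sf=P_s\mcl Lf\le1$. Each term is non-negative by monotonicity. It is also at most $4x(s)/m$, by surgery in $S$ and since $f$ is a $1/m$-Lipschitz function of $Z$. Therefore $\sum_S(\nabla_SP_sf)^2\le\min\{1,4x(s)/m\}$. The lemma follows from the identity
\[
P_t(f^2)-(P_tf)^2=\int_0^tP_{t-s}\Big(\sum\nolimits_S(\nabla_SP_sf)^2\Big)\,ds .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-tight}}

\begin{lem}\label{lem-rsw}
The ratio $\Lambda(t):=x(t)/y(t)$ is bounded.
\end{lem}

\begin{proof}
Suppose not. Since $\Lambda$ is bounded on compact sets, there is a sequence of times $t\to\infty$ along which $\Lambda(t)\to\infty$ and $\Lambda(s)\le2\Lambda(t)$ for all $s\le t$. By Lemma~\ref{lem-peierls}, along this sequence
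\begin{equation}\label{eqn-record}
x(s)\le Ce^{-\alpha(t-s)}x(t),\qquad s\in[0,t].
\end{equation}
So Lemma~\ref{lem-moment} applies with $B=Cx(t)$. Call a random quantity \emph{negligible} if its ratio with $x(t)$ tends to $0$ in probability along the sequence.

\step{Step 1: A zero-one law.} Let $Z$ be as in Lemma~\ref{lem-var} and suppose that $\liminf\BB P[Z_t\le y(t)]>0$. By~\eqref{eqn-record}, $\operatorname{Var}\log(y(t)+Z_t)\le C\log\Lambda(t)$. Chebyshev's inequality, applied twice, shows that $Z_t\le y(t)\Lambda(t)^{1/2}$ with probability tending to $1$. So $Z_t$ is negligible.

\step{Step 2: Crossing long rectangles.} By symmetry and the definition of $y$, with probability at least $\ep_1/4$ there is a path of $\mcl Z^0_t$ of length at most $y(t)$ in $U=[0,1]\times[-1,2]$ which joins the left and right sides of $U$. Pass to a subsequence along which the law of its endpoints, on this event, converges, and let $(a,a')$ be in the support of the limit. By Step 1, the distance within $U$ between any fixed neighborhoods of $a$ and $a'$ is negligible. By Lemma~\ref{lem-moment}, so is the distance within $U$ from $a$ to $a'$.

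The law of $\mcl Z^0_t$ is invariant under reflection in the vertical integer lines. Concatenating the crossings between the successive reflected images of $a$ and $a'$, we find that for each fixed integer $R$ the long crossing of $[0,R]\times[-1,2]$ has negligible length.

\step{Step 3: A grid.} Fix $k\ge2$. By Step 2 and scaling, each rectangle in $\BB S$ made of three consecutive rows, or columns, of $\mcl Z^k$ has a long crossing in $\mcl Z^k_t$ of negligible length. Project these crossings to $\mcl S_t$. Their union is connected, and each point of $\BB S$ is joined to it through at most three squares of $\mcl Z^k$. So $X_t$ is at most $6\Omega_k(t)$ plus a negligible quantity. Since $k$ is arbitrary, Lemma~\ref{lem-moment} shows that $X_t$ is negligible. But $X_t/x(t)$ has mean $1$ and is bounded in $L^{p_0}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tight}]
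The diameter $X_t$ is at most the sum of the diameters, at time $t$, of the tiles of $\mcl S_{t-s}$. The expected number of these tiles is $e^{3(t-s)}$, which gives the first inequality of (a). Since $x\asymp y$, the second inequality of (a) and assertion (d) follow from Lemma~\ref{lem-peierls}, and (b) follows from Lemma~\ref{lem-moment}. For (c), apply (d) with $L=1$ at time $t-s_0$, where $s_0$ is so large that with probability close to $1$ all squares of side $2^{-k}$ in $[-2,2]^2$ are born by time $s_0$, and then use (a). The case $t\le s_0$ is trivial.
\end{proof}

\section{Coarse graining by tiles}\label{sec-coarse}

We now compare $\mcl S_{u+s}$ with $\mcl S_u$. Conditionally on $\mcl S_u$, this is a first passage problem with i.i.d.\ cells. The difficulty is that the graph of cells has unbounded degrees, so the usual path counting fails. We will see that the side lengths along a shortest chain of cells vary slowly on average, which is enough.

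\subsection{A percolation estimate}

Fix $s\ge0$ and a tiling $\tau$ of $\BB S$ whose tiles have side at least $2^{-K}$, where $K\in\BB N$. For a path $P$ of $\tau_s$, let $\tau(P)$ be the set of tiles of $\tau$ which contain a tile of $P$.

\begin{lem}\label{lem-packing}
Let $P$ be a path of $\tau_s$, and let $B_1,\dots,B_n$ be a shortest path between two given tiles among the paths which use only tiles of $\tau(P)$. Let $2^{g_i}|B_i|$ be the largest side length of a tile of $\tau(P)$ which intersects $B_i$. Then $\sum_ig_i\le54(n+K)$.
\end{lem}

\begin{proof}
By minimality, $B_i\cap B_j=\emptyset$ for $|i-j|\ge2$, and each tile of $\tau(P)$ intersects at most three of the $B_i$. For $r\in\{2^{-K+1},\dots,1/2,1\}$, let $I_r$ be the set of $i$ with $|B_i|<r\le2^{g_i}|B_i|$. Then $\sum_ig_i=\sum_r\#I_r$.

Consider a maximal interval of indices with $|B_i|<r$, and let $\varsigma$ be the sum of the side lengths over this interval. We can split it into at most $1+\varsigma/r$ groups whose unions have diameter less than $2r$. Each group meets at most $9$ tiles of side at least $r$. So the interval contains at most $27(1+\varsigma/r)$ elements of $I_r$. If it contains neither $1$ nor $n$, then it connects two disjoint dyadic squares of side at least $r$, so $\varsigma\ge r$. Therefore
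\[
\#I_r\le54+54\sum_{i:\,|B_i|<r}|B_i|/r .
\]
We conclude by summing over $r$.
\end{proof}

Set $g=216$ and $\theta_0=2^{-g-7}$. Let $R$ be a square, not necessarily dyadic, whose side is a power of $2$. An \emph{$R$-piece} is a path $P$ of $\tau_s$ with diameter at least $\theta_0|R|$ such that every tile of $\tau(P)$ is contained in $R$. Suppose that certain paths are called \emph{rich}, according to a rule which depends only on $P$ and on the lifetimes inside the tiles of $\tau(P)$.

\begin{prop}\label{prop-perc}
There are absolute constants $\ep_0,c_0>0$ with the following property. Assume that for each $R$, the probability that some $R$-piece is not rich is at most $\ep_0$. Then with probability at least $1-e^{-K}$, every path of $\tau_s$ between points $a,a'$ with $d_\tau(a,a')\ge K+16$ has at least $c_0d_\tau(a,a')$ rich subpaths whose sets $\tau(\cdot)$ are pairwise disjoint.
\end{prop}

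\begin{proof}
Let $P$ be such a path. Take $B_1,\dots,B_n$ as in Lemma~\ref{lem-packing}, joining the tiles of $\tau$ which contain the two ends of $P$. Then $n\ge d_\tau(a,a')\ge K+16$ and $\sum_ig_i\le108n$.

\step{Step 1: Counting chains.} We have $\sum_i|\log_2(|B_{i+1}|/|B_i|)|\le216n$. There are at most $4^K$ choices for $B_1$. Given $B_i$ and $j=\log_2(|B_{i+1}|/|B_i|)$, there are at most $8\cdot2^{|j|}$ choices for $B_{i+1}$. So there are at most $C^n$ possible sequences of length $n$.

\step{Step 2: Finding pieces.} Let $\Gamma$ be a curve which runs through the tiles of $P$ in order. At most four of the $B_i$ have side larger than the diameter of $\Gamma$. Hence the set $I$ of indices with $g_i\le g$ and $|B_i|\le\operatorname{diam}\Gamma$ has at least $n/4$ elements. For $i\in I$, follow $\Gamma$ from a point of $B_i$ until it has moved distance $|B_i|/2$, and call this subcurve $\Gamma_i$. A tile of $\tau(P)$ which meets $\Gamma_i$ and is larger than $B_i$ must intersect $B_i$. So every tile of $\tau(P)$ which meets $\Gamma_i$ has side at most $2^g|B_i|$, and it lies in the square concentric with $B_i$ of side $2^{g+2}|B_i|$.

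\step{Step 3: Making the pieces disjoint.} We use the standard one-third trick. For $\mathbf v\in\{0,1/3\}^2$, the squares $2^{-k}(\BB S+\mathbf j+(-1)^k\mathbf v)$, with $k\in\BB Z$ and $\mathbf j\in\BB Z^2$, form a system in which any two squares are nested or have disjoint interiors. Each square of side $2^{-k-2}$ lies in a square of side $2^{-k}$ from one of the four systems. So for $i\in I$ we can choose such a square $R_i$, of side $2^{g+4}|B_i|$, which contains the concentric square of Step 2. Each square arises from at most $4^{g+4}$ indices.

By the pigeonhole principle, we can keep at least $cn$ distinct squares $R_i$ from one system, with all of the $\log_2|R_i|$ congruent modulo $g+7$. They form a forest under inclusion. At least half of its vertices have at most one child, and we call these \emph{selected}. We make all of these choices by a fixed rule depending only on $(B_1,\dots,B_n)$ and $I$. Say that a tile of $\tau$ \emph{belongs} to a vertex $R_i$ if it is contained in $R_i$ but not in a child of $R_i$. No tile belongs to two vertices.

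If $R_i$ is selected, its child (if any) has side at most $|B_i|/8$. So $\Gamma_i$ has a subcurve of diameter $|B_i|/8=\theta_0|R_i|$ which avoids the child. The corresponding subpath of $P$ is an $R_i$-piece which uses only tiles belonging to $R_i$.

\step{Step 4: Union bound.} Fix $(B_1,\dots,B_n)$ and $I$. Call a selected vertex $R_i$ bad if some $R_i$-piece which uses only tiles belonging to $R_i$ is not rich. These events are independent and have probability at most $\ep_0$. So the probability that half of the selected vertices are bad is at most $2^n\ep_0^{cn}$. If $\ep_0$ is small, the sum of this bound over all sequences, all $I$, and all $n\ge K+16$ is at most $e^{-K}$.
\end{proof}

To check the hypothesis of Proposition~\ref{prop-perc}, we rescale so that $|R|=1$ and $R\subset[0,2]^2$. An $R$-piece then projects to a path of $\mcl Z^0_s$, so Proposition~\ref{prop-tight}(c) applies to it, uniformly in $\tau$ and $R$.

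\subsection{Bi-Lipschitz equivalence and the exponent}

\begin{prop}\label{prop-lip}
Let $u,s\ge0$ and let $K\ge12u+16$ be an integer. With probability at least $1-Ce^{-cK}$, all tiles of $\mcl S_u$ have side at least $2^{-K}$ and, for all $a,a'\in\BB S$,
\begin{equation}\label{eqn-lip}
c\,x(s)\big(d_u(a,a')-K^9\big)\le d_{u+s}(a,a')\le2x(s)\big(d_u(a,a')+K^9\big).
\end{equation}
Furthermore, $x(t)\asymp e^{\lambda t}$ for some $\lambda\in(0,1]$.
\end{prop}

\begin{proof}
If $|S|=2^{-K}$ then $\BB E[e^{-11b(S)}]=12^{-K}$. So the probability that some square of this size is born by time $u$ is at most $e^{11u}3^{-K}\le e^{-K/12}$. Off this event, condition on $\tau=\mcl S_u$.

For the lower bound, call a path rich if its length is at least $\eta x(s)$. By Proposition~\ref{prop-tight}(c), Proposition~\ref{prop-perc} applies when $\eta$ is small.

For the upper bound, fix a shortest path of $\tau$ between each of the at most $16^K$ pairs of tiles. A path with $n$ tiles gives a path of $\tau_s$ whose length is at most a sum of $n$ independent copies of $X_s$. Add further copies, so that there are $n'=n+K^9$ of them. Truncating at $(n')^{1/4}x(s)$ and using Proposition~\ref{prop-tight}(b) and Hoeffding's inequality, we see that the sum exceeds $2n'x(s)$ with probability at most $C\exp(-c(n')^{1/8})\le C\exp(-cK^{9/8})$. A union bound gives~\eqref{eqn-lip}.

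By Proposition~\ref{prop-tight}, $d_t(\mathbf 0,\mathbf 1)/x(t)$ is tight in $(0,\infty)$, and $x$ grows exponentially. So~\eqref{eqn-lip} with $K=\lceil12u\rceil+16$ gives $x(u+s)\asymp x(u)x(s)$ for large $u$. For bounded $u$ this follows from Proposition~\ref{prop-tight}(a). Fekete's lemma, applied in both directions, gives $x(t)\asymp e^{\lambda t}$ for some $\lambda\ge\alpha$. The first assertion of Lemma~\ref{lem-var} gives $\lambda\le1$.
\end{proof}

From now on we write $D_t:=e^{-\lambda t}d_t$.

\subsection{Geodesics spend time in typical tiles}

Suppose that each tile of $\mcl S_u$ is declared to be \emph{nice} or not, according to a rule which depends only on the lifetimes inside it. Given $\eta>0$ and a path of $\mcl S_{u+s}$, say that a tile of $\mcl S_u$ is \emph{usable} for this path if it is nice and contains two tiles of the path which are at least $2\eta e^{\lambda s}$ steps apart.

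\begin{lem}\label{lem-usable}
There are absolute constants $\eta\in(0,1)$ and $\ep_2,s_0>0$ with the following property. Suppose that $s\ge s_0$, that $K\ge12u+16$ is an integer, and that each tile is nice with conditional probability at least $1-\ep_2$ given $\mcl S_u$. Then with probability at least $1-Ce^{-cK}$, every subpath of length $n\ge K^{10}x(s)$ of a shortest path of $\mcl S_{u+s}$ has at least $cn/x(s)$ usable tiles.
\end{lem}

\begin{proof}
Condition on $\tau=\mcl S_u$ as above, and let $L=6/c_0$. Call a path rich if it has a usable tile or has length at least $Lx(s)$. We first check the hypothesis of Proposition~\ref{prop-perc}.

Rescale so that $|R|=1$. Call a tile of $\tau$ in $R$ \emph{large} if its side exceeds $2^{-k}$. There are fewer than $4^k$ large tiles. Let $\tau'$ be obtained from the tiles of $\tau$ in $R$ by cutting each large tile into squares of side $2^{-k}$. Then $\tau'_s$ agrees with $\tau_s$ outside the large tiles, and it refines $\mcl Z^k_s$ on its domain. By parts (d), (b), and (c) of Proposition~\ref{prop-tight}, we can choose $k$, then $\theta$, then $\eta$ and $\ep_2$, and then $s_0$, so that with probability at least $1-\ep_0$:
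\begin{enumerate}
\item[(i)] every path of $\tau'_s$ with diameter at least $\theta_0$ has length greater than $(L+1)x(s)$;
\item[(ii)] any two points in one large tile at distance at most $\theta$ are joined by a path of $\tau'_s$ of length at most $4^{-k}x(s)$;
\item[(iii)] every path of $\tau_s$ which uses only tiles of $\tau$ in $R$ and has diameter at least $\theta$ has length at least $2\eta e^{\lambda s}+1$;
\item[(iv)] every large tile is nice.
\end{enumerate}
Let $P$ be an $R$-piece of length less than $Lx(s)$. By passing to a subpath, we may assume that it joins two points at distance at least $\theta_0$. Suppose that for each large tile $S$, the union of the tiles of $P$ in $S$ has diameter at most $\theta$. Travel along $P$ and, whenever it enters a large tile, use (ii) to jump to the point where it leaves that tile for the last time. This gives a path of $\tau'_s$ with the same endpoints and of length at most $(L+1)x(s)$, contrary to (i). So the union has diameter greater than $\theta$ for some large tile. By (iii) and (iv), this tile is usable. Thus all $R$-pieces are rich.

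Now consider a subpath as in the statement, and let $a,a'$ be points in its first and last tiles. Then $d_{u+s}(a,a')\ge n-2$, so~\eqref{eqn-lip} gives $d_u(a,a')\ge n/(3x(s))$. Proposition~\ref{prop-perc} provides $c_0n/(3x(s))$ rich subpaths which use disjoint sets of tiles of $\tau$. At most $n/(Lx(s))=c_0n/(6x(s))$ of them have length at least $Lx(s)$. The others provide distinct usable tiles.
\end{proof}

\section{The metrics at two times are nearly proportional}\label{sec-compare}

For a dyadic number $\varrho\le1/8$ of the form $2^{-j}$, consider the two thin rectangles
\[
\mathsf N^-=[0,\tfrac12-\varrho]\times[\tfrac12-\varrho,\tfrac12+\varrho],\qquad
\mathsf N^+=[\tfrac12+\varrho,1]\times[\tfrac12-\varrho,\tfrac12+\varrho],
\]
and let $G_s:=D_s(\mathsf N^-,\mathsf N^+)$. We call this configuration a \emph{gate}. Each dyadic square $Q$ has a horizontal gate and a vertical gate, obtained by scaling and rotation. We write $G^Q_s$ for the copy of $G_s$ determined by $\{Q\}_s$ and by one of these gates.

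The goal of this section is to show that a comparison for the gate which holds with probability $1/2$ forces the same comparison for all distances.

\begin{prop}\label{prop-onesided}
There are absolute constants $A,\varrho,\kappa>0$ with the following property. Let $T$ be large, let $t,\wt t\le2T^2$, and let $\frk c>0$. Let $\mcl U\subset[\sqrt T,\min\{t,\wt t\}-\sqrt T]$ be a set of at least $\sqrt T/4$ times, any two of which differ by at least $\sqrt T$, such that
\begin{equation}\label{eqn-median}
\BB P\big[G_{\wt t-u-A}\le\frk c\,G_{t-u-A}\big]\ge1/2,\qquad\forall u\in\mcl U .
\end{equation}
Then for each fixed $z,w\in\BB S$, with overwhelming probability $D_{\wt t}(z,w)\le\frk cD_t(z,w)+T^{-\kappa}$.
\end{prop}

The proof has three steps.
\begin{enumerate}
\item \textbf{Creating one shortcut.} By prolonging a bounded number of lifetimes in a usable tile, we force all nearly shortest paths to cross a gate for which the comparison in~\eqref{eqn-median} holds (Section~\ref{sec-create}).
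\item \textbf{Shortcuts are everywhere.} Each time in $\mcl U$ produces shortcuts near a definite proportion of the part of the geodesic which was not reached at earlier times (Section~\ref{sec-c\string over}).
\item \textbf{Summing along the geodesic.} A Vitali argument gives disjoint shortcuts which fill up almost all of the geodesic (Section~\ref{sec-vitali}).
\end{enumerate}

Throughout this section we write $D=D_t$ and $\wt D=D_{\wt t}$. We let $\Delta=\kappa_1\log T$ and $\delta=e^{-\lambda\Delta}$, where $\kappa_1$ is a small absolute constant chosen in Lemma~\ref{lem-cover}. We choose a shortest path $\gamma$ of $\mcl S_t$ from $z$ to $w$ by a deterministic rule. For $k\in(0,D(z,w)]$, we say that $\gamma$ is in its $\lceil ke^{\lambda t}\rceil$th tile at parameter $k$, and we let $\gamma(k)$ be a point of that tile, with $\gamma(0)=z$ and $\gamma(D(z,w))=w$.

\subsection{Creating one shortcut}\label{sec-create}

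Changing a few lifetimes can change $\gamma$ completely. So we define shortcuts in terms of all nearly shortest paths. Let
\[
\mcl G(k,\ep):=\{a\in\BB S:\ D(z,a)\le k+\ep,\ \ D(a,w)\le D(z,w)-k+\ep\}.
\]
In the next definition, $C_1$ is an absolute constant which is chosen in Lemma~\ref{lem-modify}.

\begin{defn}\label{def-shortcut}
Let $h>0$ and $\ep\in[0,\delta h]$. An interval $[k,k']\subset\BB R$ with $h/C_1\le k'-k\le h$ is an \emph{$(h,\ep)$-shortcut} if there are $a,a'\in\BB S$ such that
\begin{itemize}
\item $\wt D(a,a')\le\frk c(k'-k)+\ep$;
\item every point of $\mcl G(k,\delta h-\ep)$ is within $D$-distance $C_1\delta h+\ep$ of $a$, and every point of $\mcl G(k',\delta h-\ep)$ is within $D$-distance $C_1\delta h+\ep$ of $a'$.
\end{itemize}
\end{defn}

The condition becomes weaker as $\ep$ increases. It is also \emph{stable}: if $D$ and $\wt D$ each change by at most $\ep'$ in the uniform norm, then an $(h,\ep)$-shortcut becomes an $(h,\ep+2\ep')$-shortcut, provided that $\ep+2\ep'\le\delta h$.

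Fix $u\in\mcl U$, and set $h=e^{-\lambda u}$ and $v=u+A$. We now say what it means for $S\in\mcl S_u$ to be nice. Let $\eta$ be as in Lemma~\ref{lem-usable}, let $m<m'$ be integers with $(m')^2\le2^{m'-m-1}$ and $m'\ge m+3$, and put $\sigma=2^{-m-3}\eta$. The dyadic subsquares of $S$ of sides $2^{-m}|S|$, $2^{-m'}|S|$, and $\varrho2^{-m'}|S|$ are called \emph{blocks}, \emph{cells}, and \emph{grains}, respectively. The \emph{inner $D$-diameter} of a square $V$ is $e^{-\lambda t}X^V_{t-b(V)}$, and similarly for $\wt D$. The tile $S$ is \emph{nice} if the following hold.
\begin{enumerate}
\item[(N1)] Each block has inner $D$-diameter at most $\eta h/16$, and each cell has inner $D$-diameter at most $\sigma h/(100(m')^2)$. The inner $D$- and $\wt D$-diameters of $S$ are at most $C_2h$.
\item[(N2)] All cells are born by time $v$. Any $(m')^2$ consecutive cells in a row (resp.\ column) include a cell $Q$ whose horizontal (resp.\ vertical) gate satisfies $G^Q_{\wt t-v}\le\frk cG^Q_{t-v}$.
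\item[(N3)] Let $\mcl S^*$ be the tiling of $S$ in which each cell has age $t-v$. No tile of $\mcl S^*$ is larger than a grain. For each cell $Q$ and each of its gates, $G^Q_{t-v}\ge1/C_2$, and every path of $\mcl S^*$ with diameter at least $|Q|/4$ has length greater than $e^{\lambda(t-v)}G^Q_{t-v}$.
\item[(N4)] Each grain $V$ satisfies $X^V_{t-u-\Delta}\le C_2e^{\lambda(t-u-\Delta)}$.
\end{enumerate}

We claim that $m,m',A,\varrho,C_2$ can be chosen, in this order and as absolute constants, so that $S$ is nice with conditional probability at least $1-\ep_2$ when $T$ is large. For (N1) and (N4) this follows from Proposition~\ref{prop-tight}(b). The second part of (N2) fails with probability at most $2\cdot4^{m'}2^{-(m')^2}$, by~\eqref{eqn-median} and the independence of the cells, and the first part is likely when $A$ is large. For (N3), Proposition~\ref{prop-tight}(c) bounds the lengths of the paths in question from below, independently of $\varrho$. By part (b), the gate distances are smaller than this bound when $\varrho$ is small, and then part (c) determines $C_2$.

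For a cell $Q$ with $b(Q)\le v$ and a union $H$ of grains, let $\Phi_{Q,H}(\omega)$ be obtained from $\omega$ by adding $v-b(Q)$ to $E_Q$ and adding $\Delta$ to the lifetime of each grain of $H$. The shift of $E_Q$ lies in $[0,A]$ and depends only on the lifetimes of the ancestors of $Q$. Shifting an exponential variable by $r\ge0$ gives a law with density at most $e^r$ relative to the original one. So for fixed $S,Q,H$ and each event $\mcl A$,
\begin{equation}\label{eqn-density}
\BB P\big[S\in\mcl S_u,\ b(Q)\le v,\ \Phi_{Q,H}(\omega)\in\mcl A\big]\le Ce^{C\Delta}\,\BB P[\mcl A],
\end{equation}
where $C$ does not depend on $\kappa_1$.

\begin{lem}\label{lem-modify}
There is an absolute choice of $C_1$ for which the following holds when $T$ is large. Let $S\in\mcl S_u$ be usable for $\gamma$. Then there are $Q$ and $H$ in $S$ such that, with primes denoting objects associated with $\omega'=\Phi_{Q,H}(\omega)$:
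\begin{enumerate}
\item[(i)] $\|D-D'\|_\infty\le C_2h$ and $\|\wt D-\wt D'\|_\infty\le C_2h$;
\item[(ii)] there is an $(h,0)$-shortcut $I\subset[0,D'(z,w)]$ for $\omega'$, all of whose points are within distance $Ch$ of $D(z,S)$, such that $\gamma'$ is in a tile contained in $S$ at every parameter in the interior of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from surgery and (N1), whatever $Q$ and $H$ are. For a set $B$, let
\[
W(B):=D(z,w)-D(z,B)-D(B,w).
\]
This is the saving obtained by making $B$ free. It is increasing in $B$ and is at most the $D$-diameter of $B$, and $W(B)\le0$ if $B$ is a single point. It grows by at most $2r$ when $B$ is enlarged by points within $D$-distance $r$ of $B$.

\step{Step 1: Choosing the gate.} In each block, mark the center of the cell whose lower left corner is the center of the block. The marked points form a square lattice. Since $S$ is usable, there are $a_0,a_1\in S$ with $W(\{a_0,a_1\})\ge\eta h$. Let $\xi_0,\dots,\xi_J$ be a lattice path, monotone in both coordinates, from the marked point in a block containing $a_0$ to the marked point in a block containing $a_1$. Then $J\le2^{m+1}$. Let $\Gamma_j$ be the polygonal curve through $\xi_0,\dots,\xi_j$. We have $W(\Gamma_0)\le0$, and $W(\Gamma_J)\ge7\eta h/8$ by (N1). So there is $j\ge1$ with
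\[
W(\Gamma_j)\ge\eta h/2,\qquad W(\Gamma_j)-W(\Gamma_{j-1})\ge\sigma h .
\]
By symmetry, suppose that the step from $\xi_{j-1}$ to $\xi_j$ goes to the right. Among the $(m')^2$ cells immediately to the right of the cell centered at $\xi_{j-1}$, choose $Q$ as in (N2), and let $q$ be its center.

Delete from $\Gamma_j$ the points at distance less than $2\varrho|Q|$ from $q$. Let $H^-$ and $H^+$ be the closed $\varrho|Q|$-neighborhoods of the remaining initial and final parts, and let $H=H^-\cup H^+$. The sets $H^\pm$ are disjoint connected unions of grains, at distance at least $|Q|$ from $\partial S$. Their intersections with $Q$ are the two rectangles of its horizontal gate.

By (N1), we have $W(H)\ge W(\Gamma_j)-\sigma h/50$, $W(H^-)\le W(\Gamma_{j-1})+\sigma h/25$, and $W(H^+)\le\eta h/8$. Therefore
\begin{equation}\label{eqn-gain}
W(H)\ge\max\{0,W(H^-),W(H^+)\}+0.9\,\sigma h .
\end{equation}

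\step{Step 2: The distance across the gate.} Let $\omega^0$ be obtained from $\omega$ by shifting $E_Q$ only, and let $D^0,\wt D^0$ be the associated distances. In $\omega^0$, the tiling of $Q$ at a time $r\ge v$ is the tiling $\{Q\}_{r-v}$ of $\omega$. In particular, the tiling of $S$ at time $t$ refines $\mcl S^*$ and agrees with it in $Q$.

The set $H^-$ lies to the left of $q$, and $H^+$ is a thin horizontal rectangle to the right of $q$. So a path from $H^+$ to $H^-$ with diameter less than $|Q|/4$ stays in $Q$. Any other path from $H^+$ to $H^-$ has a subpath in $S$ with diameter at least $|Q|/4$. By (N3) and (N2),
\begin{equation}\label{eqn-gate}
\ell:=D^0(H^-,H^+)=e^{-\lambda v}G^Q_{t-v},\qquad \wt D^0(H^-,H^+)\le e^{-\lambda v}G^Q_{\wt t-v}\le\frk c\ell .
\end{equation}
By (N3) and (N1), $ch\le\ell\le\sigma h/100$. By surgery, $0\le D-D^0\le\sigma h/100$.

\step{Step 3: Nearly shortest paths use the gate.} In the rest of the proof, lengths of paths are multiplied by $e^{-\lambda t}$. Note that $e^{-\lambda t}\le\delta h$. The tilings of $\omega^0$ and $\omega'$ at time $t$ agree outside $H$. By (N4), any two points of $H^-$, or of $H^+$, are within $D'$-distance $C\delta h$ of each other. Hence
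\[
D'(z,w)\le D^0(z,H)+D^0(H,w)+\ell+C\delta h .
\]
On the other hand, a path of $\omega'$ from $z$ to $w$ with no tile in $H^+$ has length at least
\[
\min\{D^0(z,w),\ D^0(z,H^-)+D^0(H^-,w)\}-2e^{-\lambda t},
\]
as one sees by cutting it at its first and last tiles in $H^-$. The same holds with the signs exchanged. By~\eqref{eqn-gain} and Step 2, for large $T$ every path of $\omega'$ from $z$ to $w$ of length at most $D'(z,w)+\sigma h/4$ has tiles in both $H^-$ and $H^+$.

\step{Step 4: The shortcut.} In particular, $\gamma'$ has a stretch of tiles outside $H$ which is preceded by a tile in one of the sets $H^\pm$, call it $H^1$, and followed by a tile in the other, $H^2$. Let $(k,k']$ be the parameter interval of this stretch, and let $I=[k,k']$. The stretch is a path of $\omega^0$ and $\gamma'$ is a shortest path, so $\ell\le k'-k\le\ell+C\delta h$. The stretch does not leave $S$. Otherwise it would contain two disjoint subpaths in $S$ with diameter at least $|Q|/4$, and its length would exceed $2\ell$ by (N3). Since $\gamma'$ is in $S$ during $I$, assertion (i) and (N1) show that all points of $I$ are within distance $Ch$ of $D(z,S)$.

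Since $\wt D'\le\wt D^0$, by~\eqref{eqn-gate} there are $a\in H^1$ and $a'\in H^2$ with $\wt D'(a,a')\le\frk c(k'-k)$. Because $\gamma'$ is in $H^1$ at parameter $k$,
\[
D'(z,H^1)\ge k-C\delta h,\qquad D'(H^1,w)\ge D'(z,w)-k-C\delta h .
\]
Let $p\in\mcl G'(k,\delta h)$. Concatenating shortest paths from $z$ to $p$ and from $p$ to $w$ gives a path of length at most $D'(z,w)+2\delta h$. By Step 3, it has a tile in $H^1$. Whether this tile comes before or after $p$, the last display gives $D'(p,H^1)\le C\delta h$, and so $D'(p,a)\le C\delta h$. The same argument applies to $k'$, $H^2$, and $a'$. Thus $I$ is an $(h,0)$-shortcut for $\omega'$ if $C_1$ is large enough.
\end{proof}

\subsection{Shortcuts are everywhere}\label{sec-cover}

We write $|U|$ for the Lebesgue measure of a set $U\subset\BB R$.

\begin{lem}\label{lem-cover}
Let $\kappa_1$ be small enough. Let $u_1<\dots<u_N$ be elements of $\mcl U$, where $N=\lceil T^{1/3}\rceil$, and let $h_j=e^{-\lambda u_j}$. With overwhelming probability, every point of $[0,D(z,w)]$ outside a set of measure at most $1/T$ is within distance $h_j$ of an $(h_j,\delta h_j/2)$-shortcut for some $j\le N$.
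\end{lem}

\begin{proof}
For $j\le i$, put $\ep_{j,i}=T^{32}\sum_{j<l\le i}h_l$. Since $h_{j+1}\le e^{-\lambda\sqrt T}h_j$, we have $\ep_{j,i}\le\delta h_j/2$ for large $T$. Let $U_i$ be the set of points of $[0,D(z,w)]$ which, for each $j\le i$, are not within distance $\ep_{j,i}$ of any $(h_j,\ep_{j,i})$-shortcut. Then $[0,D(z,w)]=U_0\supset U_1\supset\cdots$. By Markov's inequality, it suffices to show that $\BB E|U_N|\le C\exp(-T^a)$ for some $a>0$. Fix $i\ge1$, and write $u=u_i$ and $h=h_i$.

\step{Step 1: Usable tiles near $U_i$.} Let $\mcl E$ be the event of Lemma~\ref{lem-usable} with $s=t-u$ and $K=\lceil T^3\rceil$. Cut $\gamma$ into consecutive subpaths with $\lceil T^{31}e^{\lambda s}\rceil$ tiles each, and discard the remainder. At least $|U_i|/(2T^{31}h)-1$ of their parameter intervals meet $U_i$. On $\mcl E$, each subpath has at least $cT^{31}$ usable tiles. By (N1), a nice tile is visited by at most two of the subpaths. Let $\mcl V$ be the set of tiles $S\in\mcl S_u$ which are usable for $\gamma$ and for which $D(z,S)$ is within distance $3T^{31}h$ of $U_i$. We obtain
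\begin{equation}\label{eqn-many}
\#\mcl V\ge c|U_i|/h-CT^{31}\qquad\text{on }\mcl E .
\end{equation}

\step{Step 2: Modification.} Let $S\in\mcl V$, and take $\omega'$ and $I$ from Lemma~\ref{lem-modify}. There is $k_0\in U_i(\omega)$ within distance $4T^{31}h$ of every point of $I$. We claim that
\[
I\subset U_{i-1}(\omega')\setminus U_i(\omega').
\]
Since $I$ is an $(h_i,0)$-shortcut for $\omega'$, it is disjoint from $U_i(\omega')$. Suppose that a point of $I$ is within distance $\ep_{j,i-1}$ of an $(h_j,\ep_{j,i-1})$-shortcut for $\omega'$, where $j<i$. By stability and Lemma~\ref{lem-modify}(i), that interval is an $(h_j,\ep_{j,i})$-shortcut for $\omega$. It is within distance $\ep_{j,i-1}+4T^{31}h\le\ep_{j,i}$ of $k_0$, which contradicts $k_0\in U_i(\omega)$. This proves the claim.

\step{Step 3: Counting.} Let $\mcl A_S$ be the event that $S\in\mcl S_u$ and that the parameters in $U_{i-1}\setminus U_i$ at which $\gamma$ is in a tile contained in $S$ have measure at least $h/C_1$. These parameter sets are disjoint for different $S\in\mcl S_u$, so $\sum_S\mathbf 1_{\mcl A_S}\le C_1|U_{i-1}\setminus U_i|/h$. By Step 2, if $S\in\mcl V$ then $\Phi_{Q,H}(\omega)\in\mcl A_S$ for one of a bounded number of pairs $(Q,H)$. Summing~\eqref{eqn-density} over $S,Q,H$ gives
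\[
\BB E[\#\mcl V]\le Ce^{C\Delta}\,\BB E|U_{i-1}\setminus U_i|/h .
\]
Combine this with~\eqref{eqn-many}, and choose $\kappa_1$ so that $e^{C\Delta}\le T^{1/5}$. For large $T$ we get
\[
\BB E|U_i|\le T^{1/4}\big(\BB E|U_{i-1}|-\BB E|U_i|\big)+CT^{31}h+\BB E\big[D(z,w)\mathbf 1_{\mcl E^c}\big].
\]
The last two terms are at most $Ce^{-c\sqrt T}$, since $u\ge\sqrt T$ and $D(z,w)$ is bounded in $L^2$. Iterating this inequality gives
\[
\BB E|U_N|\le C(1+T^{-1/4})^{-N}+CNe^{-c\sqrt T}\le C\exp(-cT^{1/12}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-onesided}}\label{sec-vitali}

Choose $n_*=\lceil T^{1/10}\rceil$ consecutive groups of $\lceil T^{1/3}\rceil$ elements of $\mcl U$, in increasing order. This is possible since $1/10+1/3<1/2$. Let $\overline h_n$ and $\underline h_n$ be the largest and smallest values of $e^{-\lambda u}$ in the $n$th group. With overwhelming probability, the conclusion of Lemma~\ref{lem-cover} holds for every group, $D(z,w)\le\delta^{-1/2}$, and
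\begin{equation}\label{eqn-lip2}
\wt D\le C\big(D+T^{27}e^{-\lambda\min\{t,\wt t\}}\big)\qquad\text{on }\BB S\times\BB S .
\end{equation}
Here we used Propositions~\ref{prop-tight}(b) and~\ref{prop-lip}. We work on this event.

We inductively remove disjoint shortcuts from $F_0=[0,D(z,w)]$. Suppose that after using the first $n-1$ groups we are left with a set $F_{n-1}$. It is a union of at most $1+C_1\delta^{-1/2}/\underline h_{n-1}$ intervals (one interval if $n=1$). Since $\overline h_n\le e^{-\lambda\sqrt T}\underline h_{n-1}$, with $\underline h_0:=1$, the points of $F_{n-1}$ within distance $3\overline h_n$ of its complement have measure at most $1/T$. So, apart from a set of measure $2/T$, each point of $F_{n-1}$ is within distance $h$ of an $(h,\delta h/2)$-shortcut which is contained in $F_{n-1}$, for some $h$ from the $n$th group. Such a shortcut has length at least $h/C_1$. By the Vitali covering lemma, there are finitely many disjoint shortcuts of this kind with total length at least $c(|F_{n-1}|-2/T)$. Remove them to get $F_n$. After $n_*$ steps, $|F_{n_*}|\le C/T$.

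Let $[k,k']$ be one of the removed $(h,\delta h/2)$-shortcuts. Then $\gamma(k)\in\mcl G(k,\delta h/2)$ and $\gamma(k')\in\mcl G(k',\delta h/2)$. By Definition~\ref{def-shortcut} and~\eqref{eqn-lip2},
\[
\wt D(\gamma(k),\gamma(k'))\le\frk c(k'-k)+C\delta h\le(\frk c+C\delta)(k'-k).
\]
We apply~\eqref{eqn-lip2} to the endpoints of each component of $F_{n_*}$. There are at most $C\delta^{-1/2}/\underline h_{n_*}$ components, and $e^{-\lambda\min\{t,\wt t\}}\le e^{-\lambda\sqrt T}\underline h_{n_*}$. So their total contribution is at most $C/T$. By the triangle inequality,
\[
\wt D(z,w)\le(\frk c+C\delta)D(z,w)+C/T\le\frk cD(z,w)+C\delta^{1/2}+C/T .
\]
Since $\delta=T^{-\lambda\kappa_1}$, this proves the proposition.\qed

\section{Proofs of the main results}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-cont}]
Let $T$ be large and let $r\in[0,T]$. We allow $\kappa$ to decrease from line to line.

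\step{Step 1: A common ratio.} For $1\le i\le\lfloor\sqrt T\rfloor-1$, let $s_i=i\sqrt T$ and let $\frk c_i$ be a median of $G_{s_i-A+r}/G_{s_i-A}$. By Proposition~\ref{prop-tight}, $\frk c_i\asymp1$. Let $\frk c$ be a median of the numbers $\frk c_i$. For $t\in[T,T^2]$, apply Proposition~\ref{prop-onesided} to the pair of times $(t,t+r)$, with ratio $\frk c$ and $\mcl U=\{t-s_i:\frk c_i\le\frk c\}$. Apply it again to the pair $(t+r,t)$, with ratio $1/\frk c$ and $\mcl U=\{t-s_i:\frk c_i\ge\frk c\}$. We find that for fixed $z,w$, the bound $|D_{t+r}(z,w)-\frk cD_t(z,w)|\le T^{-\kappa}$ fails with probability at most $C\exp(-T^a)$.

Take a union bound over $z,w\in2^{-k}\BB Z^2\cap\BB S$, where $k=\lceil T^{a/2}\rceil$, and use Proposition~\ref{prop-tight}(b) to control $\Omega_k(t)$ and $\Omega_k(t+r)$. This shows that for each $t\in[T,T^2]$, with overwhelming probability
\begin{equation}\label{eqn-prop}
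\|D_{t+r}-\frk cD_t\|_\infty\le T^{-\kappa}.
\end{equation}
Note that $\frk c$ depends on $T$ and $r$, but not on $t$.

\step{Step 2: The ratio is close to one.} Let $J=\lfloor T^{\kappa/2}\rfloor$, and apply~\eqref{eqn-prop} at the times $t=T+jr$ for $0\le j<J$. With overwhelming probability, $D_{T+Jr}\ge\frk c^J(D_T-JT^{-\kappa})$ if $\frk c\ge1$, and $D_{T+Jr}\le\frk c^JD_T+JT^{-\kappa}$ if $\frk c\le1$. Since the variables $D_t(\mathbf 0,\mathbf 1)$ are tight in $(0,\infty)$, it follows that $\frk c^J\asymp1$. Hence $|\frk c-1|\le C/J$. By~\eqref{eqn-prop} and Proposition~\ref{prop-tight}(b), with overwhelming probability $\|D_{T+r}-D_T\|_\infty\le T^{-\kappa}$.

\step{Step 3: Convergence.} Let $T$ be a power of $2$. Take a union bound over $r\in T^{-1}\BB Z\cap[0,T]$, and interpolate using the monotonicity of $d_t$ in $t$. With overwhelming probability, $\sup_{t\in[T,2T]}\|D_t-D_T\|_\infty\le T^{-\kappa}$. By the Borel--Cantelli lemma, a.s.\ $D_t$ converges uniformly to a limit $D_\infty$, with error $O(t^{-\kappa})$.

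The limit is symmetric, vanishes on the diagonal, and satisfies the triangle inequality. By Proposition~\ref{prop-tight}(b) and Fatou's lemma, it is continuous. By Proposition~\ref{prop-tight}(c), it is positive off the diagonal. By compactness it induces the Euclidean topology. Midpoints of shortest paths accumulate at $D_\infty$-midpoints, so it is a geodesic metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The number of tiles is a Yule process with jumps of size $3$. So a.s.\ $e^{-3t}\#\mcl S_t\to\mcl W$, where $\mcl W$ has a Gamma distribution~\cite[Chapter III]{AN72}. After $n$ cuts there are $3n+1$ tiles. Thus Theorem~\ref{thm-cont} gives the convergence, with $\beta=\lambda/3$ and $\frk d=(\mcl W/3)^{-\beta}D_\infty$.

Let $L_1$ and $L_2$ be the corner-to-corner distances in the limiting metrics of the two children of $\BB S$ which contain $\mathbf 0$ and $\mathbf 1$. Let $\mcl W'$ be the analog of $\mcl W$ for a third child. These variables are independent. We have $D_\infty(\mathbf 0,\mathbf 1)\le e^{-\lambda E_{\BB S}}(L_1+L_2)$ and $\mcl W\ge e^{-3E_{\BB S}}\mcl W'$. Hence
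\[
0<\frk d(\mathbf 0,\mathbf 1)\le(\mcl W'/3)^{-\beta}(L_1+L_2).
\]
Since $\mcl W'$ has unbounded support, $\frk d(\mathbf 0,\mathbf 1)$ takes arbitrarily small values with positive probability. So it is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-geo}]
It suffices to work with $D_\infty$. Let $U\subset\BB S$ be a finite union of dyadic squares of the same side, and let $U^\circ$ be its interior relative to $\BB S$. Let $\mcl B_U$ be the event that the conclusion of Theorem~\ref{thm-cont} holds, that some geodesic from $z$ to $w$ meets $U^\circ$, and that another one is disjoint from $U$.

Let $\omega'$ be obtained from $\omega$ by adding $r>0$ to the lifetime of each of the squares which make up $U$. Suppose that $\omega$ and $\omega'$ both belong to $\mcl B_U$. By monotonicity, $D'_\infty\le D_\infty$. For large $t$, the tiling of $U$ at time $t+r$ in $\omega'$ is its tiling at time $t$ in $\omega$, and the two tilings at time $t$ agree outside $U$. By uniform convergence, shortest paths between nearby points stay near these points. So $D'_\infty\le e^{-\lambda r}D_\infty$ locally in $U^\circ$, and $D'_\infty=D_\infty$ locally in $\BB S\setminus U$. The $D_\infty$-geodesic which meets $U^\circ$ then gives $D'_\infty(z,w)<D_\infty(z,w)$. The $D'_\infty$-geodesic which avoids $U$ gives $D_\infty(z,w)\le D'_\infty(z,w)$. This is a contradiction.

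So each line in the direction of this shift meets $\mcl B_U$ at most once, and $\BB P[\mcl B_U]=0$ by Fubini's theorem. Two distinct geodesics have distinct ranges, in which case one of the countably many events $\mcl B_U$ occurs. This proves uniqueness.

Finally, let $p_t$ be a point in a tile of a $d_t$-shortest path from $z$ to $w$. Then $D_t(z,p_t)+D_t(p_t,w)\le D_t(z,w)+e^{-\lambda t}$. So every limit point of $p_t$ lies on the unique geodesic. Since $D_t(z,p_t)$ can be prescribed up to an error $2e^{-\lambda t}$, every point of the geodesic is a limit of such points.
\end{proof}

\section{Conjectures and open questions}

Our exponent comes from subadditivity, and the proof gives little information about its value.

\begin{ques}[The exponent]
What is $\beta$? Is the Hausdorff dimension of $(\BB S,\frk d)$ equal to $1/\beta$?
\end{ques}

We have allowed paths to pass between tiles which share only a corner. Forbidding this changes distances by at most a factor of $2$, so tightness and the exponent are unaffected. We expect that the method of Section~\ref{sec-compare} also applies to this variant, but we have not checked the details.

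\begin{ques}[Universality]
Does the distance defined by adjacency along sides converge to a constant multiple of $\frk d$?
\end{ques}

The positivity of the lifetimes rules out the singular points which appear in~\cite{GHPR20}, where the subdivision never stops.

\begin{ques}[Other cascades]
Is there an analog of Theorem~\ref{thm-cont} for the tiling obtained by stopping a branching random walk whose increments take both signs, including in the phase where singular points exist?
\end{ques}

\end{document}
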